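\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\tdlc}{t.d.l.c$.$}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcE}{\mathcal{E}}

\begin{document}

\title{Elementary totally disconnected, locally compact groups of arbitrary decomposition rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every countable successor ordinal is the decomposition rank of an elementary totally disconnected, locally compact group, answering a question of Wesolek. The examples are obtained from iterated wreath products. The rank is unbounded already among compactly generated amenable groups that are locally isomorphic to the $p$-localisation of the automorphism group of the $(p+2)$-regular tree, whereas it is bounded among groups locally isomorphic to that automorphism group itself. We deduce that the elementary subgroups of the automorphism group of the $6$-regular tree do not form a Borel set.
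\end{abstract}

\section{Introduction}

A second countable totally disconnected, locally compact (\tdlc{}) group is \emph{elementary} if it can be built from profinite groups and discrete groups by forming extensions and countable increasing unions of open subgroups. This class was introduced by P. Wesolek (\cite{Wes}). Its role among \tdlc{} groups is comparable to that of soluble groups among Lie groups, and in place of the derived length it carries an ordinal-valued invariant, the decomposition rank. Wesolek asked whether the ranks of all elementary groups are bounded by a single countable ordinal (see \cite{Wes}, \cite{WesSurvey}). In this paper we show that they are not.

We write $T_k$ for the $k$-regular tree. Two topological groups are `locally isomorphic' if they have isomorphic open subgroups.

\begin{defn}\label{rankdef}
The \emph{discrete residual} $\Res(G)$ of a \tdlc{} group $G$ is the intersection of its open normal subgroups. The \emph{decomposition rank} of an elementary group is determined by the rules $\xi(\{1\})=1$ and
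\[ \xi(G) = \Big(\sup_i \xi(\Res(O_i))\Big)+1 \qquad (G \neq \{1\}),\]
where $O_1 \le O_2 \le \dots$ are compactly generated open subgroups with union $G$. In particular, $\xi(G)=\xi(\Res(G))+1$ if $G$ is non-trivial and compactly generated.
\end{defn}

Groups of infinite rank appear in \cite{Wes}. Reid and Wesolek (\cite{RW}) reached rank $\omega^2+1$, and J. V. Pinto e Silva (\cite{Pin}) reached $\omega^\omega+1$, which to our knowledge is the largest rank in the literature. The difficulty lies at limit ordinals. If $\lambda$ is a limit ordinal, a group of rank $\lambda+1$ is never compactly generated, and to go further one needs a compactly generated elementary group of at least that rank. Embedding into a compactly generated group is not possible for all second countable \tdlc{} groups (\cite{CC}). We obtain the following.

\begin{thm}\label{mainthm}
Let $p$ be a prime and let $S$ be a $p$-Sylow subgroup of the pointwise stabiliser of an edge in $\Aut(T_{p+2})$. For every countable ordinal $\alpha$ there is an amenable elementary group $H=\langle V,a,\theta,f\rangle$ such that:
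\begin{enumerate}[(i)]
\item $\xi(H)>\alpha$;
\item $V$ is an open compact subgroup of $H$ isomorphic to $S$;
\item $\theta$ and $f$ normalise $V$, and $a$ is an involution with $|V:V\cap aVa^{-1}|=p$.
\end{enumerate}
\end{thm}

This determines the possible values of the rank.

\begin{cor}\label{allranks}
The ranks of elementary groups are exactly the countable successor ordinals. The ranks of non-trivial compactly generated elementary groups are exactly the ordinals $\gamma+2$ with $\gamma$ countable. For each prime $p$, all of these values are attained by amenable groups with an open pro-$p$ subgroup. In particular, no elementary group has every elementary group as a quotient of a closed subgroup.
\end{cor}

In the language of \cite{Reid}, the group $S$ is a local $p$-Sylow subgroup of $\Aut(T_{p+2})$, and part (ii) of the theorem says that $H$ is locally isomorphic to the $p$-localisation of $\Aut(T_{p+2})$. The passage to a Sylow subgroup cannot be omitted.

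\begin{prop}\label{ambient}
For each $k\ge 3$, there is a countable bound on the ranks of the elementary groups that are locally isomorphic to $\Aut(T_k)$.
\end{prop}

Our construction resembles the $p$-localisation of C. D. Reid (\cite{Reid}): we fix a Sylow subgroup, pass to its commensurator and declare the Sylow subgroup open. As in the tree examples in (\cite{Reid}, \S4), an element of the resulting group can have infinitely many local actions outside the Sylow subgroup, provided that all but finitely many of them normalise it. We shall only ever use one generator that fails to normalise the Sylow subgroup, namely $a$. However many other generators have accumulated, they can then be stored as the local actions of a single element $f$. This restores compact generation after each limit stage.

The other ingredients also have precedents. The permutation groups involved are modelled on the wreath powers of P. Hall (\cite{Hall}), and iterated wreath products with a shift are used to raise the rank in \cite{RW} and \cite{Pin}. Storing countably many generators in one element is a device of B. H. Neumann and H. Neumann (\cite{NN}). For the analogous hierarchy of discrete elementary amenable groups, see \cite{OO}.

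\

Since the index in Theorem \ref{mainthm} (iii) does not depend on $\alpha$, arbitrarily large ranks occur among the closed subgroups of one familiar group.

\begin{thm}\label{treethm}
\begin{enumerate}[(i)]
\item For every countable ordinal $\alpha$, there is a closed vertex-transitive subgroup of $\Aut(T_6)$ that is elementary of rank greater than $\alpha$.
\item In the Chabauty space of closed subgroups of $\Aut(T_6)$, the set of elementary subgroups is not analytic, and hence not Borel.
\end{enumerate}
\end{thm}

Part (ii) follows from part (i) by a boundedness argument of the kind used for discrete groups by Wesolek and J. Williams (\cite{WW}).

\section{Decomposition rank}

We need the following basic facts about elementary groups.

\begin{thm}[Wesolek: see \cite{Wes}, \S\S3--4]\label{wesfacts}
\begin{enumerate}[(i)]
\item The class of elementary groups is closed under taking closed subgroups, Hausdorff quotients, extensions and countable increasing unions of open subgroups.
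\item Definition \ref{rankdef} assigns a countable successor ordinal to every elementary group, independently of the choice of the subgroups $O_i$.
\item If $L$ is a closed subgroup or a Hausdorff quotient of the elementary group $G$, then $\xi(L)\le\xi(G)$.
\end{enumerate}
\end{thm}

The operations in (i) also preserve amenability, and compact groups and abelian groups are amenable. We can therefore establish that a group is elementary and amenable in a single argument.

The next lemma is a special case of a known bound for extensions (\cite{RW}); we include the short proof.

\begin{lem}\label{extlem}
Let $G$ be an elementary group and let $N$ be a compact or discrete normal subgroup of $G$. Then $\xi(G)\le 1+\xi(G/N)$. In particular, $\xi(G)=\xi(G/N)$ if $\xi(G)$ is infinite.
\end{lem}

\begin{proof}
We use induction on $\xi(G/N)$. If $G=N$, every open subgroup of $G$ has trivial discrete residual, so $\xi(G)\le 2$. Otherwise, let $(O_i)$ be as in Definition \ref{rankdef} and let $R_i$ be the preimage in $G$ of $\Res(O_iN/N)$. Then $\Res(O_i)\le R_i$ and $\xi(R_i/N)<\xi(G/N)$, so $\xi(\Res(O_i))\le 1+\xi(R_i/N)$ by induction. Taking the supremum over $i$ and adding $1$ gives the inequality.
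\end{proof}

\begin{lem}\label{attain}
Let $G$ be an elementary group and let $\beta<\xi(G)$. Then $G$ has a closed subgroup of rank $\beta+1$. If $\beta$ is a successor ordinal, this subgroup can be chosen to be compactly generated.
\end{lem}

\begin{proof}
We may assume $\beta\ge1$. Among the closed subgroups of rank at least $\beta+1$, let $L$ be one of least rank. Write $L$ as an increasing union of non-trivial compactly generated open subgroups $O_i$. Each $\Res(O_i)$ has smaller rank than $L$, so has rank at most $\beta$. Hence $\xi(L)=\beta+1$ and $\sup_i\xi(\Res(O_i))=\beta$. If $\beta$ is a successor, the supremum is attained at some $i$, and then $\xi(O_i)=\beta+1$.
\end{proof}

\section{Localisation of wreath powers}

\begin{defn}\label{portrait}
Let $X$ be a countable set with a base point $o$ and let $I$ be a countable linearly ordered set. Write $X^{(I)}$ for the set of functions $y:I\to X$ such that $y_i=o$ for all but finitely many $i$; its base point is the constant function $o$. A \emph{node of level $i$} is a pair $(i,y)$ with $y\in X^{(I_{>i})}$. The \emph{base node} $b_i$ is the one for which $y$ is constant with value $o$.

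A \emph{portrait} is a function $g$ from the set of nodes to $\Sym(X)$ such that, outside finitely many levels, all values of $g$ fix $o$. It acts on $X^{(I)}$ by
\[ (gy)_i = g(i,y|_{I_{>i}})\,y_i .\]
\end{defn}

This is a permutation of $X^{(I)}$. Indeed, in the equation $gy=z$ we must have $y_i=o$ except at the exceptional levels and on the support of $z$, and the finitely many remaining coordinates are determined one at a time in decreasing order. The permutation determines the portrait, and we identify the two. The same formula defines a level-preserving action on nodes. The portraits form a group, in which
\begin{equation}\label{mult}
(gh)(v)=g(hv)\,h(v), \qquad (ghg^{-1})(gv)=g(hv)\,h(v)\,g(v)^{-1}.
\end{equation}
We say a portrait is \emph{supported} on a set of nodes if it takes the value $1$ elsewhere. By (\ref{mult}), if $h$ is supported on one level and $g$ is supported on strictly higher levels, then
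\begin{equation}\label{shiftconj}
(ghg^{-1})(v)=h(g^{-1}v) \quad\text{for every node } v.
\end{equation}

For the rest of the paper, fix a prime $p$, let $\Omega=\{0,1,\dots,p\}$ with base point $0$, and let $C=\langle(1\;2\;\dots\;p)\rangle$. Thus $C$ is a $p$-Sylow subgroup of $\Sym(\Omega)$, and $0$ is its only fixed point.

\begin{defn}
Let $X_I=\Omega^{(I)}$ and let $U_I\le\Sym(X_I)$ be the group of portraits with all values in $C$.
\end{defn}

Elements of $U_I$ preserve the support of each point. So the image of a given point depends on only finitely many values of the portrait, and on the points with support in a given finite set, $U_I$ acts as a finite iterated wreath product of copies of $C$. Hence $U_I$ is a pro-$p$ subgroup of $\Sym(X_I)$, on which the topology of pointwise convergence agrees with the product topology on portraits. The base point is its only fixed point: any other point is moved by a portrait supported on $b_i$, where $i$ is the largest element of the support of the point.

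\begin{lem}\label{sylow}
If $I$ is non-empty and has no least element, then $U_I$ is isomorphic to the group $S$ of Theorem \ref{mainthm}.
\end{lem}

\begin{proof}
Let $\mcD_I$ be the rooted tree of finite strictly decreasing sequences in $I$. Given a node $(i,y)$, let $i_1>\dots>i_k$ be the support of $y$. The node is then specified by the vertex $d=(i_1,\dots,i_k,i)$ of $\mcD_I$ and the word $w=y_{i_1}\dots y_{i_k}$ over $\{1,\dots,p\}$. An element $u\in U_I$ leaves $d$ unchanged, and applies $u(d|_j,w|_{j-1})$ to the $j$-th letter of $w$, where $|_j$ denotes the initial segment of length $j$. In view of (\ref{mult}), the profinite group $U_I$ depends only on the rooted tree $\mcD_I$. Under our hypothesis, every vertex of $\mcD_I$ has countably infinitely many children, so the isomorphism type of $U_I$ does not depend on $I$. Identifying the roots of two such trees gives another such tree, so also $U_I\times U_I\cong U_I$.

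Now let $I$ be the set of negative integers. The nodes are then the vertices of the rooted tree of finite words over $\Omega$. Let $R$ be the automorphism group of this tree. Comparing orders on each finite ball shows that $U_I$ is a $p$-Sylow subgroup of $R$. The pointwise stabiliser of an edge in $\Aut(T_{p+2})$ is $R\times R$, so $S\cong U_I\times U_I\cong U_I$.
\end{proof}

\begin{defn}
Let $\Lambda_I$ be the \emph{localisation} of $\Sym(X_I)$ at $U_I$, that is, the commensurator of $U_I$ in $\Sym(X_I)$, with the group topology in which $U_I$ is open and has its original topology.
\end{defn}

This is the construction of (\cite{Reid}, Definition 1.1). It makes sense here because conjugation by any element of the commensurator restricts to a homeomorphism between two closed subgroups of finite index in $U_I$. Thus $\Lambda_I$ is a \tdlc{} group acting continuously on $X_I$. A subgroup generated by $U_I$ and countably many further elements contains $U_I$ with countable index, so it is second countable.

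Let $J$ be a non-empty convex subset of $I$, and let $J_+$ and $J_-$ be the parts of $I$ above and below $J$. Then $X_I=X_{J_+}\times X_J\times X_{J_-}$. We regard $\Sym(X_J)$ as a subgroup of $\Sym(X_I)$ by letting it act on the middle coordinate of those points whose first coordinate is the base point, and fix all other points. These embeddings are compatible with chains of convex subsets.

\begin{lem}\label{convex}
Let $J$ be a non-empty convex subset of $I$. There is a closed subgroup $K$ of $U_I$ such that $U_I=K\rtimes U_J$, the group $\Sym(X_J)$ normalises $K$, and $K\cap\Sym(X_J)=\{1\}$. Consequently:
\begin{enumerate}[(i)]
\item every $g\in\Sym(X_J)$ satisfies $|U_I:U_I\cap gU_Ig^{-1}|=|U_J:U_J\cap gU_Jg^{-1}|$, and if $g$ normalises $U_J$ then it normalises $U_I$;
\item if $U_J\le G\le\Lambda_J$, then $U_IG$ is an open subgroup of $\Lambda_I$ with compact normal subgroup $K$ and quotient $G$.
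\end{enumerate}
\end{lem}

\begin{proof}
Consider the nodes $(i,y)$ such that $i\in J$ and $y$ vanishes on $J_+$. They form a $U_I$-invariant set, which we can identify with the set of nodes for $J$. Restricting portraits to this set is a continuous homomorphism $U_I\to U_J$ that is the identity on $U_J$. Let $K$ be its kernel.

Let $Z$ be the set of points whose first coordinate is the base point. The group $U_I$ preserves $Z$. An element of $K$ acts on $Z=X_J\times X_{J_-}$ by $(y,z)\mapsto(y,k_yz)$, where the elements $k_y\in U_{J_-}$ can be chosen arbitrarily, and independently of the action outside $Z$. Conjugation by an element of $\Sym(X_J)$ permutes the $k_y$ and does not change the action outside $Z$. Hence $\Sym(X_J)$ normalises $K$, and it is clear that the two groups intersect trivially. Parts (i) and (ii) follow by working in $K\rtimes\Sym(X_J)$.
\end{proof}

\section{Elementary groups of large rank}

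From now on, each ordered set $I$ has a distinguished element, and inclusions of ordered sets preserve it. Taking $J$ to consist of this element, we regard $\Sym(\Omega)$ as a subgroup of $\Lambda_I$. Let $a\in\Lambda_I$ be the transposition $(0\;1)$. It moves the base point of $X_I$, and Lemma \ref{convex} (i) gives
\begin{equation}\label{indexp}
|U_I:U_I\cap aU_Ia^{-1}|=|C:C\cap aCa^{-1}|=p.
\end{equation}

\begin{defn}
A subgroup $G$ of $\Lambda_I$ is \emph{admissible} if it contains $U_I$ with countable index, is elementary and amenable, and is generated by $a$ together with $\N_G(U_I)$.
\end{defn}

The next proposition is the main step. The group $G$ in it need not be compactly generated.

\begin{prop}\label{step}
Let $G\le\Lambda_I$ be admissible. Let $I'=\bZ\times I$, ordered lexicographically with the integer coordinate taking precedence, and identify $I$ with the convex subset $\{0\}\times I$. Write $V=U_{I'}$. Then there are elements $\theta,f\in\Lambda_{I'}$ normalising $V$ such that:
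\begin{enumerate}[(i)]
\item $G'=\langle V,G,\theta,f\rangle$ is admissible;
\item $H=\langle V,a,\theta,f\rangle$ satisfies $\xi(H)>\xi(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $X=X_I$ and $U=U_I$, and let $o$ be the base point of $X$. Then $X_{I'}=X^{(\bZ)}$. Throughout this proof, nodes and portraits are those of Definition \ref{portrait} for $X^{(\bZ)}$, so that levels are integers and portraits take values in $\Sym(X)$. Grouping the original nodes according to their integer coordinate shows that $V$ consists of the portraits with all values in $U$.

Let $\theta$ be the shift $(\theta y)_m=y_{m-1}$. Conjugation by $\theta$ moves portraits up by one level, so $\theta$ normalises $V$. For $x\in G$, let $x_m$ be the portrait supported on $b_m$ with value $x$. Then $x_m=\theta^mx_0\theta^{-m}$, and $x\mapsto x_0$ is our chosen embedding of $G$.

Since $G$ is admissible, there are elements $\tau_2,\tau_3,\dots$ of $\N_G(U)$ such that
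\[ G=\langle U,a,\tau_2,\tau_3,\dots\rangle. \]
Set $\tau_1=1$. Let $O$ be the $U$-orbit of $ao$; it is finite and does not contain $o$. For $k\ge1$, let $E_k$ be the set of nodes $(0,y)$ such that $y_k\in O$ and $y_j=o$ for all positive $j\neq k$. These sets are finite, pairwise disjoint and $V$-invariant. Define the portrait $f$ by
\[ f(v)=\tau_k \;\text{ if } v\in E_k, \qquad f(v)=1 \;\text{ otherwise.}\]
For $u\in V$ we have $f(uv)=f(v)\in\N_G(U)$ at every node $v$, so $fuf^{-1}\in V$ by (\ref{mult}). The same applies to $f^{-1}$, whose portrait has value $\tau_k^{-1}$ on $E_k$. Thus $f$ normalises $V$.

(i) By Lemma \ref{convex} (i), the group $\N_G(U)$ normalises $V$. Hence $G'$ is generated by $a$ together with $\N_{G'}(V)$. It is also generated by $V$ and countably many further elements, so $|G':V|$ is countable. It remains to show that $G'$ is elementary and amenable. For $n\ge0$, let
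\[ W_n=\langle V,\;\theta^mG\theta^{-m},\;\theta^mf\theta^{-m} \;:\; |m|\le n\rangle, \]
and let $W=\bigcup_nW_n$. Then $W$ is an open normal subgroup of $G'$ with cyclic quotient, so it is enough to consider a fixed $W_n$.

For a node $v=(m,y)$, let $t(v)$ be the largest $j$ such that $y_j\neq o$, with $t(b_m)=-\infty$. Set
\[ D(v)=\begin{cases} U\langle\tau_{t(v)-m}\rangle & \text{if } |m|\le n \text{ and } t(v)>n,\\ U & \text{otherwise.}\end{cases}\]
Thus $U$ is normal in $D(v)$, with cyclic quotient. We claim that every $g\in W_n$ is a portrait with the following properties:
\begin{enumerate}[(a)]
\item all values of $g$ lie in $G$, and those at levels outside $[-n,n]$ lie in $U$;
\item $g(v)\in D(v)$ for all but finitely many nodes $v$.
\end{enumerate}
A portrait $g$ satisfying (a) preserves, for each $j>n$, the condition $y_j=o$ and its negation. Hence $D(gv)=D(v)$ for all $v$, and it follows from (\ref{mult}) that the portraits satisfying (a) and (b) form a group. This group contains $V$ and $\theta^mG\theta^{-m}$ for $|m|\le n$. The portrait $\theta^mf\theta^{-m}$ takes the value $\tau_k$ on a finite set of nodes $v$ of level $m$ with $t(v)=m+k$. This value lies in $D(v)$ when $m+k>n$, which is the case for all but finitely many $k$. The claim follows.

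Let $Y_m$ be the set of nodes of level $m$, and let $A_m$ be the kernel of the action of $W_n$ on $Y_m$. Equivalently, $A_m$ consists of the elements of $W_n$ supported on levels at most $m$. We have a series of closed normal subgroups
\[ \{1\}\le A_{-n-1}\le A_{-n}\le\dots\le A_n\le W_n. \]
By (a), we have $A_{-n-1}\le V$ and $W_n=VA_n$, so the first and last factors are profinite.

For $|m|\le n$, restricting portraits to $Y_m$ identifies $A_m/A_{m-1}$ with a subgroup $L$ of the direct power $G^{Y_m}$. In the quotient topology, the image $U^{Y_m}$ of $V\cap A_m$ is an open subgroup of $L$ and carries the product topology. Let $L_0$ consist of the elements of $L$ with all but finitely many coordinates in $U$. By (b), the open subgroup $L_0$ contains all commutators of $L$, so it is normal and $L/L_0$ is a countable discrete abelian group. Moreover $L_0$ is the union, over an increasing sequence of finite sets $F\subseteq Y_m$, of the open subgroups
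\[ L\cap\big(G^F\times U^{Y_m\setminus F}\big). \]
Each of these is an open subgroup of $G^F\times U^{Y_m\setminus F}$, and so is elementary and amenable. By Theorem \ref{wesfacts} (i), the same is true in turn of $L_0$, $L$, $W_n$, $W$ and $G'$.

(ii) The group $H$ is open in $G'$, so it is elementary. It is compactly generated and contains $a_m$ for every $m\in\bZ$. Let $R=\Res(H)$. Note that $R\le W$, since $H\cap W$ is an open normal subgroup of $H$.

Write $U_m=\{u_m : u\in U\}$. Every identity neighbourhood in $V$ contains $U_m$ for all sufficiently large $m$, and the groups $U_m$ are conjugate under powers of $\theta$. So every open normal subgroup of $H$ contains all of them, that is, $U_m\le R$ for all $m$. The only fixed point of $aUa^{-1}$ in $X$ is $ao\neq o$, so we can choose $s\in aUa^{-1}$ that moves $o$. Set $r=s_1$. Then $r\in a_1U_1a_1^{-1}\le R$. The node $c=r^{-1}b_0$ has level $0$; its coordinate at $1$ is different from $o$, and its other coordinates are $o$.

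Let $Q$ be the stabiliser of the node $b_0$ in $R$, an open subgroup of $R$. By (\ref{mult}), the map
\[ \phi:Q\to G;\quad g\mapsto g(b_0) \]
is a homomorphism. It is continuous on $Q\cap V$, and hence continuous. We will show that $\phi$ is surjective. Its image contains $U$, because $U_0\le Q$.

Suppose $h\in H$ is a portrait supported on level $0$ such that $h(c)=1$. The commutator $q=rh^{-1}r^{-1}h$ lies in $R$. By (\ref{shiftconj}) it is supported on level $0$, so it fixes $b_0$, and
\[ \phi(q)=h(r^{-1}b_0)^{-1}\,h(b_0)=h(b_0). \]
Taking $h=a_0$ shows that $a\in\phi(Q)$. For $k\ge2$, take $h=a_k^{-1}fa_k$. By (\ref{shiftconj}), we have $h(v)=f(a_kv)$ for all $v$. The node $a_kb_0$ lies in $E_k$, so $h(b_0)=\tau_k$. The node $a_kc$ differs from $o$ in two coordinates, namely $1$ and $k$, so it lies in none of the sets $E_j$, and $h(c)=1$. Hence $\tau_k\in\phi(Q)$.

Thus $\phi(Q)=G$. As the groups involved are second countable and locally compact, $\phi$ is open, so $G$ is a quotient of $Q$. By Theorem \ref{wesfacts} (iii),
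\[ \xi(H)=\xi(R)+1\ge\xi(Q)+1\ge\xi(G)+1. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
For each countable ordinal $\alpha$, we construct a countable ordered set $I_\alpha$ and an admissible subgroup $G_\alpha$ of $\Lambda_{I_\alpha}$ with $\xi(G_\alpha)>\alpha$. We arrange that for $\beta<\alpha$, the set $I_\beta$ is convex in $I_\alpha$ and $G_\beta\le G_\alpha$.

Let $I_0$ have one element and let $G_0$ be the finite group $\langle C,a\rangle$.

Given $I_\alpha$ and $G_\alpha$, apply Proposition \ref{step}, and set $I_{\alpha+1}=\bZ\times I_\alpha$, $G_{\alpha+1}=G'$ and $H_\alpha=H$. Since $H_\alpha$ is open in $G_{\alpha+1}$, we have $\xi(G_{\alpha+1})\ge\xi(H_\alpha)>\xi(G_\alpha)\ge\alpha+1$.

Let $\lambda$ be a countable limit ordinal. Set $I_\lambda=\bigcup_{\beta<\lambda}I_\beta$, so that each $I_\beta$ is convex in $I_\lambda$, and set
\[ G_\lambda=\bigcup_{\beta<\lambda}U_{I_\lambda}G_\beta. \]
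By Lemma \ref{convex} (ii), this is an increasing union of open subgroups of $\Lambda_{I_\lambda}$, each of which has a compact normal subgroup with quotient $G_\beta$. Hence $G_\lambda$ contains $U_{I_\lambda}$ with countable index, and is elementary and amenable. By Lemma \ref{convex} (i), it is generated by $a$ together with elements that normalise $U_{I_\lambda}$. So $G_\lambda$ is admissible. Theorem \ref{wesfacts} (iii) gives $\xi(G_\lambda)>\beta$ for all $\beta<\lambda$, and as the rank is a successor ordinal, $\xi(G_\lambda)>\lambda$.

The group $H_\alpha=\langle V,a,\theta,f\rangle$ is now as required. It is open in $G_{\alpha+1}$, so it is elementary and amenable, and it has rank greater than $\alpha$. The set $\bZ\times I_\alpha$ has no least element, so $V\cong S$ by Lemma \ref{sylow}. Part (iii) follows from Proposition \ref{step} and (\ref{indexp}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{allranks}]
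Every rank is a countable successor ordinal. For a non-trivial compactly generated group, the rank is $\xi(\Res(G))+1$, and so has the form $\gamma+2$. Conversely, by Lemma \ref{attain}, all the values in question are attained by closed subgroups of the groups $H_\alpha$, and such subgroups are amenable and have an open pro-$p$ subgroup. The last assertion follows from Theorem \ref{wesfacts} (iii).
\end{proof}

\section{Groups acting on regular trees}

Let $U$ be a profinite group in which no non-trivial element has open centraliser. The isomorphisms between open subgroups of $U$, taken up to agreement on an open subgroup, form a \tdlc{} group $\Comm(U)$. Every \tdlc{} group locally isomorphic to $U$ has a continuous open homomorphism to $\Comm(U)$ with discrete kernel (\cite{BEW}). An open compact subgroup $U$ of $\Aut(T_k)$ satisfies the hypothesis for $k\ge3$, and P-E. Caprace and T. De Medts (\cite{CDM}) have shown that in this case $\Comm(U)$ is Neretin's group of almost automorphisms of $T_k$, which is second countable.

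\begin{proof}[Proof of Proposition \ref{ambient}]
A second countable \tdlc{} group has only countably many open compact subgroups, each of countable index, and hence only countably many compactly generated open subgroups. So there is a countable ordinal $\beta$ bounding the ranks of the elementary compactly generated open subgroups of Neretin's group.

Let $G$ be elementary and locally isomorphic to $\Aut(T_k)$. Every compactly generated open subgroup $O$ of $G$ maps onto one of these groups with discrete kernel, so $\xi(O)\le1+\beta$ by Lemma \ref{extlem}. Hence $\xi(G)\le1+\beta+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{treethm}]
(i) We may assume $\alpha$ is infinite. Take $p=2$ and $H=H_\alpha$. In the construction of $f$, choose $\tau_2$ to be the shift introduced in $G_1$. The square of this shift does not preserve supports, so $\tau_2^2\notin U_{I_\alpha}$, and therefore $f^2\notin V$.

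Form the connected graph with vertex set $H/V$ in which $gV$ is adjacent to $gsV$ for all $s\in VaV\cup\{\theta^{\pm1},f^{\pm1}\}$. The double coset $VaV$ consists of two cosets of $V$, neither of which meets the normaliser of $V$. The four cosets $\theta^{\pm1}V$ and $f^{\pm1}V$ are distinct from $V$ and from each other. To see this, note that $f^2\notin V$, and that $f$ and the elements of $V$ preserve the largest integer in the support of a point of $X_{I_\alpha}^{(\bZ)}$ whenever that integer is positive, while $\theta$ increases it by one. So the graph is $6$-regular.

The group $H$ acts vertex-transitively on this graph, with closed image and with compact kernel $K$. By Lemma \ref{extlem}, $\xi(H/K)=\xi(H)>\alpha$. The lifts of the elements of $H/K$ to the universal cover form a closed vertex-transitive subgroup of $\Aut(T_6)$. It has a countable discrete normal subgroup, the group of deck transformations, with quotient $H/K$. By Theorem \ref{wesfacts}, it is elementary of rank greater than $\alpha$.

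(ii) Let $\mcE$ be the set of elementary closed subgroups, and suppose that $\mcE$ is analytic. Let $B_k$ be the pointwise stabiliser in $\Aut(T_6)$ of the ball of radius $k$ around a fixed vertex. For a closed subgroup $G$ and a finite tuple $F$ of elements of $G$, put $O(G,F)=\langle G\cap B_0,F\rangle$. This is a compactly generated open subgroup of $G$, and $G$ is an increasing union of such subgroups.

The group $\Res(O(G,F))$ is the intersection over $k$ of the normal closures of $G\cap B_k$ in $O(G,F)$. It is therefore a Borel function of $(G,F)$. Indeed, dense sequences in the groups $G\cap B_k$ can be selected in a Borel manner (\cite{Kec}, Theorem 12.13), the closed subgroup generated by a sequence is a Borel function of the sequence, and the intersection of a decreasing sequence of closed subgroups is its Chabauty limit.

Write $L\prec G$ if $G\in\mcE$, $G\neq\{1\}$ and $L=\Res(O(G,F))$ for some finite tuple $F$ in $G$. This relation is analytic. It is well-founded, because $L\prec G$ implies $\xi(L)<\xi(G)$. A well-founded analytic relation has countable height (\cite{Kec}, Theorem 31.1), so the heights $\rho(G)=\sup\{\rho(L)+1 : L\prec G\}$ are bounded by a countable ordinal. On the other hand, induction using Definition \ref{rankdef} gives $\xi(G)\le\rho(G)+1$ for all $G\in\mcE$. This contradicts part (i).
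\end{proof}

\end{document}
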